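# Polynomial-Time Learning of Polytopes and ReLU Networks from Quantum Examples under Log-Concave Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we show that an intersection of $m$ halfspaces in $\mathbb R^n$ can be learned to error $\varepsilon$ from quantum examples in time $\mathrm{poly}(n,m,1/\varepsilon)$, under every isotropic log-concave distribution. The distribution is unknown, no queries are made, and the halfspaces are arbitrary. Positive examples suffice. In particular, a polytope with polynomially many facets can be learned in polynomial time from the uniform superposition over its points, which settles the quantum-sample version of a problem of Frieze, Jerrum and Kannan and of Goyal and Rademacher. The learner weights each example by a narrow Gaussian function and measures the frequency of the result. We prove that every relevant hyperplane is revealed in this way with inverse polynomial probability. The same measurement learns one-hidden-layer ReLU networks of polynomial width and weight in polynomial time. From noisy classical examples, this task is hard under lattice assumptions even for Gaussian inputs.

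## I. Introduction

Learning a convex polyhedron from random examples is among the oldest problems of computational learning theory. In the supervised version [1], points from an underlying distribution are labelled by membership in an unknown intersection of $m$ halfspaces. In the unsupervised version, raised by Frieze, Jerrum and Kannan [2], one observes only uniformly distributed points of the unknown body. Goyal and Rademacher [3] showed that general convex bodies require superpolynomially many samples, and asked whether polytopes with $\mathrm{poly}(n)$ facets can be learned in $\mathrm{poly}(n)$ time.

Polynomial-time algorithms are known for special shapes, such as parallelepipeds [2] and simplices [4]. With labels and Gaussian inputs, time $n^{\mathrm{poly}(1/\varepsilon)\log m}$ suffices [5]. For log-concave inputs, the algorithm of [6] is exponential in $m$, and the recent algorithm of Patel and Vempala [7] takes time $2^{\tilde O(\sqrt n)}$ when $m=\mathrm{poly}(n)$. The related class of one-hidden-layer ReLU networks is cryptographically hard, even with Gaussian inputs and polynomially small label noise [8]. Both classes become tractable when the learner may choose its own inputs [9], [10].

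Quantum examples, introduced by Bshouty and Jackson [11], keep the learner passive but present the data in superposition. For worst-case distributions they save only a constant factor in samples [12], and cryptographic barriers remain [13]. It has therefore been asked for which natural distributions and function classes they help [14], [15]. The closest results on $\mathbb R^n$ concern a single unknown direction or point. Lewis, Gilboa and McClean [15] learn one periodic neuron under sufficiently flat distributions. Krivcenko, Nguyen and de Wolf [16] learn one halfspace under the Gaussian distribution. Liu [17] locates the center of a ball from the uniform superposition over it.

In this paper, we obtain polynomial running time for polynomially many hyperplanes in arbitrary position, under an unknown log-concave distribution. No margin, separation or smoothness is assumed. To our knowledge, no polynomial-time learner from classical or quantum examples was known for either class, even for Gaussian inputs.

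The learners use one measurement, which weights the amplitude by a narrow Gaussian window and then samples a frequency. If the window meets a single hyperplane, the weighted amplitude has a heavy frequency tail along the normal and is nearly Gaussian in all other directions. This is the principle behind the wave front set [18], and its use on quantum samples is due to Liu [17]. Our contribution is to make it quantitative for an arbitrary arrangement of hyperplanes, some of which may nearly coincide or cancel, and for a density that may have singularities of its own.

Section II describes the sampling model. Section III introduces the measurement and a criterion for detecting a hyperplane. Section IV presents the learners and their guarantees, and Section V specializes them to the problems above. Section VI concludes. All proofs are collected in the Appendix.

## II. Learning from quantum examples

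### A. Preliminaries

We write $|\cdot|$ for the Euclidean norm, $B(x,R)$ for a closed ball, $\|\cdot\|$ for the Lebesgue $L^2$ norm, and $\hat u=\mathcal F[u]$ for the unitary Fourier transform. The letter $C$ denotes absolute constants whose value may change.

A hyperplane is represented by $\ell(x)=\langle a,x\rangle-b$ with $|a|=1$. Hyperplanes are compared in the metric
$$d(\ell,\ell')\triangleq\min_{\pm}\big(|a\mp a'|+|b\mp b'|\big).$$

**Definition 1.** A log-concave probability density $p$ on $\mathbb R^n$ is *$\kappa$-regular* if $X\sim p$ satisfies $\mathrm{cov}[X]\succeq\kappa^{-2}I$ and $\mathrm E|X|^2\le\kappa^2$.

An isotropic log-concave density is $\sqrt n$-regular. We use the following standard facts. In L-2 to L-4, $p$ is $\kappa$-regular with mean $x_0$.

- **(L-1)** Marginals of log-concave functions are log-concave. A measure $\mu$ with a log-concave density satisfies $\mu(tA+(1-t)A')\ge\mu(A)^t\mu(A')^{1-t}$ for convex $A,A'$ and $0<t<1$ [19].
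- **(L-2)** The orthogonal projections of $p$ onto lines and planes have densities bounded by $\kappa$ and $C\kappa^2$, respectively [20, Lemma 5.5 and Theorem 5.14].
- **(L-3)** $\Pr[|X|>t\kappa]\le e^{1-t}$ for $t>1$ [20, Lemma 5.17].
- **(L-4)** $p\ge e^{-2n}\sup p$ on $B(x_0,1/(9\kappa))$ [20, Theorem 5.14], [21].
- **(L-5)** A log-concave random vector with $\Pr[|X|\le R]\ge2/3$ satisfies $\mathrm E|X|^2\le CR^2$ [22].

We use the same symbol for a probability density and its measure.

### B. The sampling model

A *quantum sample* of a density $p$ is a copy of the state $\sqrt p\in L^2(\mathbb R^n)$. A *quantum example* of a discrete-valued function $k$ under $p$ is a copy of
$$\int\sqrt{p(x)}\,|x\rangle|k(x)\rangle\,dx. \tag{1}$$
For a real function $f$ observed in Gaussian noise of variance $\sigma^2$, a quantum example is a quantum sample of the joint density of input and label, namely
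$$\sqrt{p(x)\,\phi_\sigma(u-f(x))}\in L^2(\mathbb R^{n+1}), \tag{2}$$
where $\phi_\sigma$ is the $\mathcal N(0,\sigma^2)$ density. Measuring any of these states in the position basis gives the corresponding classical sample.

We first work with continuous registers, and count single-coordinate measurements and arithmetic operations. Subsection IV-C transfers the results to qubits.

## III. The Gaussian-windowed Fourier measurement

In this section we define the measurement and give a sufficient condition for it to reveal a given hyperplane.

### A. The measurement

Let $w_1(t)\triangleq(2\pi)^{-1/4}e^{-t^2/4}$ and $w(z)\triangleq\prod_jw_1(z_j)$, so that $w^2$ is the standard Gaussian density.

**Definition 2.** The *windowed Fourier measurement* of width $\delta$, applied to a unit vector $\psi\in L^2(\mathbb R^n)$, returns a pair $(Y,\Xi)$ with density
$$Q(y,\xi)\triangleq\big|\mathcal F[\psi(y+\delta\,\cdot)\,w](\xi)\big|^2. \tag{3}$$
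Its *reading* is the hyperplane $\hat\ell(x)\triangleq\langle\Xi/|\Xi|,\,x-Y\rangle$.

This is the squeezed heterodyne measurement of quantum optics [23].

**Proposition 1 (Properties of the measurement).**

1) Equation (3) defines a quantum measurement that acts on each coordinate separately.
2) Replacing $\psi$ by a unit vector $\psi'$ changes the probability of any event by at most $2\|\psi-\psi'\|$.
3) Marginally, $Y\sim X+\delta G$ and $\Xi\sim\delta X'+G/2$, where $X\sim|\psi|^2$, $X'\sim|\hat\psi|^2$, and $G$ is an independent standard Gaussian vector.

[A proof is given in Appendix A]

### B. Detection of a hyperplane

Let $m$ be the number of hyperplanes, $\kappa$ a regularity bound and $\varepsilon$ the target error. All scales are powers of a single number $M\ge C_0(n+m+\kappa+1/\varepsilon)$:
$$\eta=M^{-7},\quad L=M^2,\quad T=M^{11},\quad r=M^{-60},\quad\theta=M^{-210},\quad\delta=M^{-300},\quad\tau=M^{-1200}. \tag{4}$$
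Here $C_0$ is a sufficiently large absolute constant, so constant factors can be absorbed into powers of $M$. The exponents have not been optimized.

We first isolate a region on which the density varies slowly.

**Proposition 2 (Core of a log-concave density).** Every $M$-regular density $p$ admits a convex set $\Omega\subseteq B(0,M^2)$, called its *core*, such that $p(\Omega)\ge1-4M^{-10}$ and, for all $x\in\Omega$ and $|u|\le M^{-13}$,
$$p(x)\ge e^{-M^2}\sup p,\qquad|\log p(x+u)-\log p(x)|\le M^{15}|u|. \tag{5}$$
[A proof is given in Appendix B]

Let $D_rv(t)\triangleq v(t+r)-2v(t)+v(t-r)$. We call a measurable function $h:\mathbb R\to\mathbb R$ *rough* if
$$|h(t)|\le1+|t|\quad\text{and}\quad\|D_r(hw_1)\|^2\ge5M^{-196}. \tag{6}$$

**Proposition 3 (Detection criterion).** Let $p$ be $M$-regular with core $\Omega$, let $\psi=\sqrt p\,U$ be a unit vector with $|U|\le2$, and let $\ell(x)=\langle a,x\rangle-b$. Suppose that every $y$ in a set $W$ with $p(W)\ge\delta M^{-77}$ satisfies the following conditions:

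- **(A-1)** Some point of $\Omega$ lies within $M^{-200}$ of $y$, and $|\ell(y)|\le M^{-200}$.
- **(A-2)** There are a rough function $h$, a vector $g\perp a$ with $|g|\le2$, and $\beta\in\mathbb C$ with $|\beta|\le M/\delta$, all allowed to depend on $y$, such that
$$\int_{|z|\le L}\big|\mathrm{Re}\{\beta U(y+\delta z)\}-h(\langle a,z\rangle)-\langle g,z\rangle\big|^2w^2(z)\,dz\le M^{-200}.$$

Then $\Pr[d(\hat\ell,\ell)\le\eta]\ge\tau$. The same holds if the coordinates of $(Y,\Xi)$ are first rounded to multiples of $M^{-10}$.
[A proof is given in Appendix C]

The criterion says nothing about the remaining readings, most of which are useless. The learners below never have to recognize the useful ones.

## IV. The proposed learners

### A. Polyhedra

Let $K=\{x:\ell_i(x)\le0,\ i=1,\ldots,m\}$, where $\ell_i(x)=\langle a_i,x\rangle-b_i$. The learner receives quantum samples of a density $\nu$ supported on $K$ and proceeds as follows.

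1. Obtain $N_1=\lceil M/\tau\rceil$ readings. Let $\mathcal D$ consist of their normals and the $n$ coordinate vectors, each taken with both signs.
2. Draw $N_2=\lceil100M|\mathcal D|\rceil$ classical samples $X_1,\ldots,X_{N_2}$ and output
$$\hat K\triangleq\Big\{x:\langle u,x\rangle\le\max_j\langle u,X_j\rangle\ \text{ for all }u\in\mathcal D\Big\}. \tag{7}$$

**Theorem 1 (Learning polyhedra from positive samples).** Suppose that:

- **(B-1)** $\mu$ is a measure with a log-concave density $q$, which need not be integrable, and $0<\mu(K)<\infty$.
- **(B-2)** The density $\nu=q\mathbb 1_K/\mu(K)$ is $\kappa$-regular.

Then, without knowledge of $\mu$, the learner runs in time $\mathrm{poly}(n,m,\kappa,1/\varepsilon)$, and with probability at least $0.98$,
$$\mu(\hat K\triangle K)\le\varepsilon\,\mu(K).$$
[A proof is given in Appendix D]

Condition B-2 is only a normalization. From $\mathrm{poly}(n)$ classical samples one can find, with probability $0.99$, an affine map that makes $\nu$ $C\sqrt n$-regular. If the measurement may be carried out in these coordinates, the dependence on $\kappa$ disappears.

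### B. One-hidden-layer ReLU networks

Write $t_+=\max(t,0)$ and consider
$$f(x)=c_0+\langle v,x\rangle+\sum_{i=1}^mc_i\,(\ell_i(x))_+,\qquad|c_0|+|v|+\sum_{i=1}^m|c_i|\le1,\qquad|b_i|\le\kappa. \tag{8}$$
The weights may have either sign. Networks with polynomially bounded weights take this form after rescaling. The learner proceeds as follows.

1. Obtain polynomially many readings $\hat\ell_k$ from the input register, ignoring the label register. Discard those whose offset exceeds $2M$ in absolute value.
2. Draw polynomially many classical examples. Minimize, to within $M^{-2}$, the empirical squared error over linear combinations of
$$1,\quad x_1,\ldots,x_n,\quad(\hat\ell_k)_+,\quad(-\hat\ell_k)_+ \tag{9}$$
whose coefficient vector has $\ell_1$ norm at most $M^2$. Output the resulting network $\hat f$.

**Theorem 2 (Learning ReLU networks).** Let $p$ be an unknown $\kappa$-regular density and let $f$ satisfy (8). Suppose that one of the following holds:

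- **(C-1)** The examples are given by (2), with $1/\kappa\le\sigma\le\kappa$.
- **(C-2)** The examples are given by (1), where $k$ is integer-valued and $|\Delta k(x)-f(x)|\le\Delta$ for a known precision $\Delta\le\tau$.

Then $\mathrm E(\hat f(X)-f(X))^2\le\varepsilon^2$, for $X\sim p$, with probability at least $0.98$. The running time is $\mathrm{poly}(n,m,\kappa,1/\varepsilon)$ under C-1 and $\mathrm{poly}(1/\Delta)$ under C-2.
[A proof is given in Appendix E]

Condition C-2 covers noiseless labels with a sufficiently large, logarithmic number of bits. The proof borrows two ideas. Function values are encoded as phases, as in Jordan's gradient algorithm [24]. Nearly identical neurons are merged before regressing on candidate neurons, as in the query algorithm of Chen, Klivans and Meka [10].

### C. Implementation on qubits

Divide each continuous coordinate into intervals of length $\zeta$ and restrict it to $[-M^3,M^3)$. The *grid version* of a sample or example is the superposition over the resulting cells whose squared amplitudes are the conditional cell probabilities. In (1), the label is evaluated at the center of the cell, and under C-2 it is the integer nearest to $f/\Delta$. This is a quantum example in the usual sense of [11].

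**Theorem 3 (Finite precision).** There is an absolute constant $C_1$ with the following property. Let $\zeta\le M^{-C_1}$ and, under C-2, $\zeta\le\Delta^{C_1}$. Then Theorems 1 and 2 and Corollaries 1 and 2 below hold for the grid versions, with success probability at least $0.9$. The learners use $\mathrm{poly}(1/\zeta)$ quantum gates and arithmetic operations.
[A proof is given in Appendix F]

## V. Examples

### A. Polytopes from uniform samples

Taking $\mu$ to be Lebesgue measure in Theorem 1 answers the question of [2], [3] for quantum samples.

**Corollary 1.** Let $K\subset\mathbb R^n$ be a polytope with $m$ facets whose uniform distribution is $\kappa$-regular. From copies of $\mathbb 1_K/\sqrt{\mathrm{vol}(K)}$ one can compute, in time $\mathrm{poly}(n,m,\kappa,1/\varepsilon)$ and with probability at least $0.98$, a polytope $\hat K$ with $\mathrm{vol}(\hat K\triangle K)\le\varepsilon\,\mathrm{vol}(K)$.

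By the remark after Theorem 1, with continuous registers this applies to every full-dimensional polytope, with no dependence on $\kappa$.

### B. Intersections of halfspaces from labelled examples

**Corollary 2.** Let $p$ be an unknown $\kappa$-regular density and let $K$ be an intersection of $m$ halfspaces. From quantum examples of $\mathbb 1_K$ under $p$ one can compute, in time $\mathrm{poly}(n,m,\kappa,1/\varepsilon)$ and with probability at least $0.95$, an intersection of halfspaces $\hat K$ with $p(\hat K\triangle K)\le\varepsilon$.
[A proof is given in Appendix G]

Table I compares these guarantees with the published results for classical examples that are known to us.

**Table I.** Running times for $m=\mathrm{poly}(n)$, constant $\varepsilon$ and isotropic inputs.

| Problem | Classical examples | Quantum examples (this paper) |
|---|---|---|
| Polytopes, uniform samples | polynomial for special shapes [2], [4] | $\mathrm{poly}(n)$ |
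| Intersections, Gaussian inputs | $n^{O(\log n)}$ [5] | $\mathrm{poly}(n)$ |
| Intersections, log-concave inputs | $2^{\tilde O(\sqrt n)}$ [7] | $\mathrm{poly}(n)$ |
| ReLU networks, log-concave inputs, noisy labels | hard under lattice assumptions, already for Gaussian inputs [8] | $\mathrm{poly}(n)$ |

## VI. Conclusion

In this paper polyhedra and one-hidden-layer ReLU networks of polynomial size were shown to be learnable in polynomial time from quantum examples under unknown log-concave distributions. Each copy, and each coordinate within a copy, is measured separately, and all further processing is classical.

The results depend on coherence, and the question of [3] for classical samples is not resolved here. The polynomials have very large degree, and the hypotheses contain more hyperplanes than the target. We have not addressed adversarial corruption or the cost of preparing the examples.

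## Appendix

### A. Proof of Proposition 1

Let $S\psi(y,\xi)\triangleq\mathcal F[\psi(y+\delta\,\cdot)w](\xi)$. By Plancherel's theorem in $\xi$,
$$\int Q(y,\xi)\,d\xi=\int|\psi(y+\delta z)|^2w^2(z)\,dz.$$
This gives the law of $Y$ and shows that $S$ is an isometry into $L^2(\mathbb R^{2n})$. Since $S$ is a tensor product of one-dimensional isometries, parts 1) and 2) follow.

The Fourier transform of $S\psi$ in $y$ is $\hat\psi(\omega)\hat w(\xi-\delta\omega)$, and $|\hat w|^2$ is the $\mathcal N(0,I/4)$ density. Plancherel's theorem in $y$ gives the law of $\Xi$. ∎

### B. Proof of Proposition 2

Let $x_0$ be the mean of $p$, let $\bar p=\sup p$, and let $V=\log(\bar p/p)$, a nonnegative convex function. By L-4 and log-concavity,
$$p\big((1-s)x+s(x_0+u)\big)\ge e^{-2ns}p(x)\qquad\text{for }0<s<1,\ |u|\le\tfrac1{9M}. \tag{10}$$
Since $(1-s)^ne^{-2ns}\ge1-3ns$, a change of variables gives, for measurable $A$,
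$$p\big((1-s)A+sx_0\big)\ge(1-3ns)\,p(A). \tag{11}$$

Integrating $p((x+x')/2)\ge\sqrt{p(x)p(x')}$ over $x$ and maximizing over $x'$ gives $\int\sqrt{p\bar p}\le2^n$. Hence $p(\{V>M^2\})\le2^ne^{-M^2/2}$. By L-3, the convex set $A\triangleq\{V\le M^2\}\cap B(0,M^2)$ therefore satisfies $p(A)\ge1-M^{-10}$. By L-4 it contains $B(x_0,1/(9M))$.

Set $s=M^{-11}$ and $\Omega\triangleq(1-s)A+sx_0\subseteq A$. By (11), $p(\Omega)\ge1-4M^{-10}$. The first bound in (5) holds on all of $A$.

For $x\in\Omega$, convexity gives $B(x,M^{-13})\subseteq B(x,s/(9M))\subseteq A$, so $0\le V\le M^2$ on this ball. Convexity of $V$ then gives $V(x\pm u)-V(x)\le M^{15}|u|$ for $|u|\le M^{-13}$. These two differences have a nonnegative sum, so each is also at least $-M^{15}|u|$. ∎

### C. Proof of Proposition 3

Write $\xi_\perp$ for the component of $\xi$ orthogonal to $a$, and define
$$E\triangleq\{\xi:|\langle a,\xi\rangle|\ge T,\ |\xi_\perp|\le M\}.$$
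Suppose that $Y\in W$ and $\Xi\in E$. Then $\pm\Xi/|\Xi|$ is within $M^{-10}$ of $a$, and by A-1, $|Y|\le2M^2$ and $|\ell(Y)|\le M^{-200}$. Hence $d(\hat\ell,\ell)\le3M^{-8}$. Rounding the outcome adds at most $M^{-8}$, and $4M^{-8}\le\eta$. It therefore suffices to prove that
$$\int_EQ(y,\xi)\,d\xi\ge\delta^2M^{-200}p(y)\qquad\text{for }y\in W, \tag{12}$$
since integration over $W$ then gives probability at least $\delta^3M^{-277}\ge\tau$.

Fix $y\in W$ and define
$$u(z)\triangleq\frac{\mathrm{Re}\{\beta\psi(y+\delta z)\}}{\sqrt{p(y)}}\,w(z),\qquad u_1(z)\triangleq h(\langle a,z\rangle)w(z),\qquad u_2(z)\triangleq\langle g,z\rangle w(z).$$
Note that $\|u_1\|,\|u_2\|\le2$. By A-1 and (5), $p(y)\ge\frac12e^{-M^2}\sup p$, and $\big|\sqrt{p(y+\delta z)/p(y)}-1\big|\le CM^{-185}$ for $|z|\le L$.

Outside this ball, $|u|\le C(M/\delta)e^{M^2/2}w$ and $|u_1|+|u_2|\le3(1+|z|)w$, whereas
$$\int_{|z|>L}(1+|z|)^2w^2\le Ce^{-L^2/8}\int e^{|z|^2/4}w^2=C\,2^{n/2}e^{-M^4/8}.$$
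Combining these bounds with A-2 gives
$$\|u-u_1-u_2\|\le2M^{-100}. \tag{13}$$

Let $\Pi$ be the orthogonal projection onto functions whose Fourier transform is supported in $E$. Put $v=hw_1$, so that $\|v\|\le2$. Then
$$\|D_rv\|^2=\int\big(2\sin(rt/2)\big)^4|\hat v(t)|^2dt\le4(rT)^4+16\int_{|t|\ge T}|\hat v|^2.$$
Since $(rT)^4=M^{-196}$, condition (6) gives $\int_{|t|\ge T}|\hat v|^2\ge M^{-196}/16$.

The function $u_1$ is the product of $v(\langle a,z\rangle)$ and the Gaussian window on $a^\perp$. The latter has at least half of its spectral mass in $\{|\xi_\perp|\le M\}$. Hence $\|\Pi u_1\|\ge M^{-98}/6$.

Since $g\perp a$, the factor of $u_2$ along $a$ is $w_1$, and so $\|\Pi u_2\|^2\le8e^{-2T^2}$. By (13) we conclude that $\|\Pi u\|\ge M^{-99}$.

Finally, $E=-E$, so $\Pi$ commutes with taking real parts. Therefore,
$$|\beta|^2\int_EQ(y,\xi)\,d\xi=\|\Pi[\beta\psi(y+\delta\,\cdot)w]\|^2\ge p(y)\|\Pi u\|^2\ge M^{-198}p(y).$$
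As $|\beta|\le M/\delta$, this proves (12). ∎

### D. Proof of Theorem 1

Let $x_0$ be the mean of $\nu$. Throughout this proof, $tA$ denotes the dilation of $A$ by the factor $t$ about $x_0$. By L-4, $K$ contains $B(x_0,1/(9M))$, so
$$\ell_i(x_0)\le-\tfrac1{9M},\qquad i=1,\ldots,m. \tag{14}$$

Let $I$ be the set of indices $i$ with $\Pr[d(\hat\ell,\ell_i)\le\eta]\ge\tau$, and let $K_I\triangleq\{x:\ell_i(x)\le0,\ i\in I\}$. Lemma 2, stated below, shows that $\mu(K_I)\le(1+1/M)\mu(K)$.

Consider the following three events.

1) For every $i\in I$, some $u\in\mathcal D$ satisfies $|u-a_i|\le\eta$. This fails with probability at most $me^{-M}$.
2) All the $X_j$ lie in $B(0,M^2)$. By L-3, this fails with probability at most $N_2e^{1-M}$.
3) $\nu(\hat K)\ge1-1/M$. By exchangeability, a fresh sample violates any one constraint in (7) with probability at most $1/(N_2+1)$. By Markov's inequality, this event fails with probability at most $0.01$.

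All three hold with probability at least $0.98$, and we assume that they do. The coordinate constraints in (7) give $\hat K\subseteq B(0,M^3)$. For $x\in\hat K$, $i\in I$ and $u$ as in 1),
$$\langle a_i,x\rangle\le\max_j\langle u,X_j\rangle+\eta M^3\le b_i+2M^{-4}.$$
By (14), it follows that $\hat K\subseteq(1+s)K_I$ with $s=18M^{-3}$.

By (11), applied to $\nu$, we have $\mu((1-s)K_I)\ge(1-3ns)\mu(K)$. Hence, by L-1,
$$\mu(\hat K)\le\frac{\mu(K_I)^2}{\mu((1-s)K_I)}\le\frac{(1+1/M)^2}{1-54M^{-2}}\,\mu(K)\le(1+3/M)\,\mu(K).$$
Therefore,
$$\mu(\hat K\triangle K)=\mu(\hat K)-\mu(K)+2\mu(K\setminus\hat K)\le5\mu(K)/M\le\varepsilon\mu(K).\qquad∎$$

**Lemma 1.** Let $p$ be $M$-regular and let $\ell_1,\ldots,\ell_m$ be any hyperplanes. Let $Z$ be the set of $y\in B(0,2M^2)$ such that $|\ell_i(y)|,|\ell_j(y)|\le\delta L$ for some pair with $d(\ell_i,\ell_j)>\theta$. Then $p(Z)\le\delta M^{-79}$.

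*Proof.* Fix a pair that contributes a point $y$ to $Z$, and orient it so that $\langle a_i,a_j\rangle\ge0$. Evaluating at $y$ gives $|b_i-b_j|\le2\delta L+2M^2|a_i-a_j|$. Since $d(\ell_i,\ell_j)>\theta$, we obtain $|a_i-a_j|\ge\theta/(4M^2)$.

The sine of the angle between the normals is at least $|a_i-a_j|/\sqrt2$. Hence, in the plane that they span, the two slabs meet in a parallelogram of area at most $C\delta^2L^2M^2/\theta$. Applying L-2 and summing over at most $M^2$ pairs gives
$$p(Z)\le C\delta^2M^{10}/\theta=C\delta M^{-80}.\qquad∎$$

**Lemma 2.** Under conditions B-1 and B-2, $\mu(K_I)\le(1+1/M)\mu(K)$.

*Proof.* Suppose otherwise. We will find an index $i\notin I$ to which Proposition 3 applies, which is a contradiction.

For $x\in K$ and $t\ge1$, log-concavity and L-4 give $q(x_0+t(x-x_0))\le e^{2n(t-1)}q(x)$. Thus $\mu(tK)$ is finite. Since boundaries of convex sets are null, the function $t\mapsto\mu(K_I\cap tK)$ is continuous, and it increases from $\mu(K)$ to $\mu(K_I)$. Hence there is a convex set $K'$ with
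$$K\subseteq K'\subseteq K_I,\qquad\mu(K')=(1+1/M)\mu(K).$$

Let $p\triangleq q\mathbb 1_{K'}/\mu(K')$. Since $\nu\le(1+1/M)p$, the covariance of $p$ is at least half that of $\nu$, and $p(B(0,3\kappa))\ge2/3$. By L-5, $p$ is $M$-regular. Let $\Omega$ be its core. The state received by the learner is
$$\sqrt\nu=\sqrt p\,U,\qquad U=\sqrt{1+1/M}\;\mathbb 1_K.$$

Let $\gamma\triangleq\max_i\ell_i$ and $\Phi(s)\triangleq p(\Omega\cap\{\gamma\le s\})$. Since $\gamma$ is convex, $\Phi$ is log-concave by L-1. We have $\frac12\le\Phi(0)\le\frac M{M+1}$. Moreover, $\gamma$ is 1-Lipschitz and $\gamma(x_0)<0$, so $\gamma\le2M^2$ on $\Omega$. Thus
$$\Phi(2M^2)=p(\Omega)\ge\Big(1+\frac1{2M}\Big)\Phi(0),$$
and log-concavity gives
$$\Phi(\delta)-\Phi(0)\ge\Phi(0)\,\frac\delta{2M^2}\log\Big(1+\frac1{2M}\Big)\ge\frac\delta{16M^3}.$$
By Lemma 1 and the pigeonhole principle, there is an index $i$ for which
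$$W\triangleq\{y\in\Omega\setminus Z:\ 0<\gamma(y)=\ell_i(y)\le\delta\}$$
has $p(W)\ge\delta M^{-5}$. Since $\Omega\subseteq K'\subseteq K_I$, this index is not in $I$.

Condition A-1 holds on $W$ for $\ell=\ell_i$. To verify A-2, fix $y\in W$, put $t_0=\ell_i(y)/\delta\in(0,1]$, and let $|z|\le L$. Every index $j$ has $\ell_j(y)\le\delta t_0$.

If $\ell_j(y)<-\delta L$, then $\ell_j(y+\delta z)<0$. Otherwise $|\ell_j(y)|\le\delta L$, and since $y\notin Z$ we have $d(\ell_i,\ell_j)\le\theta$. The case $|a_i+a_j|+|b_i+b_j|\le\theta$ would give $|\ell_i(x_0)+\ell_j(x_0)|\le\theta M$, contrary to (14). Hence $|a_i-a_j|\le\theta$, and
$$\ell_j(y+\delta z)\le\delta\big(t_0+\langle a_i,z\rangle+\theta L\big).$$

It follows that $y+\delta z\in K$ when $\langle a_i,z\rangle\le-t_0-\theta L$. On the other hand, $y+\delta z\notin K$ when $\langle a_i,z\rangle>-t_0$. With $h=\mathbb 1_{(-\infty,-t_0]}$, $g=0$ and $\beta=(1+1/M)^{-1/2}$, the integral in A-2 is therefore at most $\theta L\le M^{-200}$.

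Finally, for $t\in(-t_0,-t_0+r)$ we have $D_r(hw_1)(t)=w_1(t-r)\ge w_1(2)$. Thus $\|D_r(hw_1)\|^2\ge r/C$, and $h$ is rough. Proposition 3 now gives $i\in I$. ∎

### E. Proof of Theorem 2

Join two units $i,j$ when $d(\ell_i,\ell_j)\le\theta$, and call the connected components *clusters*. In each cluster $J$ choose one member as a representative $\ell_J$. Every $j\in J$ then has $d(\ell_j,\ell_J)\le M\theta$. Using $t_+=t+(-t)_+$, reorient the units so that
$$|a_j-a_J|+|b_j-b_J|\le M\theta,\qquad j\in J. \tag{15}$$
This gives
$$f=f_0+\sum_Jf_J,\qquad f_J\triangleq\sum_{j\in J}c_j(\ell_j)_+,$$
where $f_0$ is affine with slope of norm at most $1$ and constant term at most $1+M$ in absolute value.

Let $c_J\triangleq\sum_{j\in J}c_j$. Call $J$ *significant* if $|c_J|\ge M^{-4}$ and each side of $\ell_J$ has $p$-measure at least $M^{-9}$. By Lemma 3, stated below, if $J$ is significant and $\lambda\in[1/M,2/M]$, a reading of the state $\sqrt p\,e^{\mathrm i\lambda f}$ is within $\eta$ of $\ell_J$ with probability at least $\tau$.

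We first show that the learner finds all significant clusters. Under C-1, the reduced state of the input register has kernel
$$\sqrt{p(x)p(x')}\,e^{-(f(x)-f(x'))^2/(8\sigma^2)}.$$
It is therefore the mixture of the states $\sqrt p\,e^{\mathrm i\lambda f}$ with $\lambda\sim\mathcal N(0,1/(4\sigma^2))$. The interval $[1/M,2/M]$ has probability at least $M^{-3}$. Hence each reading is within $\eta$ of $\ell_J$ with probability at least $\tau'\triangleq M^{-3}\tau$.

Under C-2, the kernel is $\sqrt{p(x)p(x')}\,\mathbb 1\{k(x)=k(x')\}$. The reduced state is the mixture of the states $\sqrt p\,e^{\mathrm i\lambda\Delta k}$ with $\lambda$ uniform on $[0,2\pi/\Delta)$. For $\lambda\in[1/M,2/M]$, such a state is within $\lambda\Delta\le\tau/4$ of $\sqrt p\,e^{\mathrm i\lambda f}$. By Proposition 1, we may take $\tau'\triangleq\Delta\tau/(4\pi M)$.

In both cases, $\lceil M/\tau'\rceil$ readings include an $\eta$-approximation of every significant $\ell_J$, except with probability $me^{-M}$.

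Next, we approximate $f$ by the features (9). All errors in this step are in $L^2(p)$. By (15), replacing every $f_J$ by $c_J(\ell_J)_+$ costs at most $2M^2\theta$ in total. We then treat the clusters as follows.

- If $|c_J|<M^{-4}$, delete the term. The total cost is at most $m\cdot M^{-4}\cdot2M\le2M^{-2}$.
- Otherwise, if one side of $\ell_J$ has measure below $M^{-9}$, replace $(\ell_J)_+$ by whichever of $0$ and $\ell_J$ agrees with it on the other side. By L-3, the $L^4(p)$ norm of $\ell_J$ is at most $CM$. By the Cauchy–Schwarz inequality and $\sum_J|c_J|\le1$, the total cost is at most $CM^{-5/4}$.
- If $J$ is significant, replace $\ell_J$ by a suitably oriented reading. The total cost is at most $2M\eta$.

The result is a combination $f^*$ of the features (9) within $1/M$ of $f$. Its coefficient vector has $\ell_1$ norm at most $2\sqrt n+2M+2\le M^2$.

It remains to analyze the regression. Each feature, and the label ($u$ under C-1, $\Delta k$ under C-2), has $L^4$ norm at most $CM$. By Chebyshev's inequality and a union bound, polynomially many classical examples estimate the expectations of all their pairwise products to within $M^{-7}$, with probability $0.99$. The empirical and population squared errors then differ by at most $(M^2+1)^2M^{-7}\le M^{-2}$ on the feasible set.

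Thus the population squared error of $\hat f$ exceeds that of $f^*$ by at most $3M^{-2}$. Under C-1, this error is the squared distance to $f$ plus $\sigma^2$. Under C-2, its square root is within $\Delta$ of the distance to $f$. In both cases $\hat f$ is within $3/M\le\varepsilon$ of $f$. The minimization is a convex quadratic program of polynomial size, so it takes polynomial time. ∎

**Lemma 3.** Let $J$ be significant and let $\lambda\in[1/M,2/M]$. A reading of $\sqrt p\,e^{\mathrm i\lambda f}$ satisfies $d(\hat\ell,\ell_J)\le\eta$ with probability at least $\tau$.

*Proof.* We apply Proposition 3 with $U=e^{\mathrm i\lambda f}$. Write $\ell_J(x)=\langle a,x\rangle-b$, let $H=\{\ell_J=0\}$, and let $\Omega$ be the core of $p$.

The marginal of $p\mathbb 1_\Omega$ along $a$ is log-concave and supported in $[-M^2,M^2]$. It has mass at least $M^{-9}/2$ on each side of $b$. On at least one side, it is bounded by its value at $b$. Hence
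$$\int_{\Omega\cap H}p\ge M^{-11}/4. \tag{16}$$

Fix $x\in\Omega\cap H$. By (15), for $j\in J$ we have $\ell_j(x+sa)=\alpha_j(s-s_j)$, where $1-M\theta\le\alpha_j\le1$ and $|s_j|\le2M^{-207}$. The second difference of $s\mapsto f_J(x+sa)$ with step $r\delta$ is
$$\Gamma_x(s)=\sum_{j\in J}c_j\alpha_j\,\big(r\delta-|s-s_j|\big)_+.$$
This function is bounded by $r\delta$ in absolute value, and its support has length at most $2mr\delta$. Furthermore,
$$\Big|\int\Gamma_x\Big|=(r\delta)^2\Big|\sum_{j\in J}c_j\alpha_j\Big|\ge(r\delta)^2M^{-4}/2.$$
Let $S_x\triangleq\{s:|\Gamma_x(s)|\ge r\delta M^{-5}/8\}$. Its complement contributes at most $(r\delta)^2M^{-4}/4$ to the integral, so $S_x$ has length at least $r\delta M^{-4}/4$.

Every $s\in S_x$ is within $r\delta$ of some $s_j$. In particular $|s|\le M^{-200}$, and $p(x+sa)\ge p(x)/2$ by (5). Define
$$W\triangleq\{x+sa:\ x\in\Omega\cap H,\ s\in S_x\}\setminus Z.$$
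Condition A-1 holds on $W$. By (16), Fubini's theorem and Lemma 1,
$$p(W)\ge\delta M^{-75}/32-\delta M^{-79}\ge\delta M^{-77}.$$

To verify A-2, fix $y=x+sa\in W$. Some $j\in J$ has $|\ell_j(y)|\le r\delta$. Since $y\notin Z$, every $i\notin J$ has $|\ell_i(y)|>\delta L$. Hence $f-f_J$ is affine on $B(y,\delta L)$, with slope of norm at most $2$. Let $g$ be the component of this slope orthogonal to $a$, and set
$$F(z)\triangleq\frac{f(y+\delta z)-f(y)}\delta,\qquad h(t)\triangleq F(ta),\qquad\beta\triangleq\frac{-\mathrm i\,e^{-\mathrm i\lambda f(y)}}{\lambda\delta}.$$
Then $|\beta|\le M/\delta$, and $F$ and $h$ are 1-Lipschitz and vanish at zero. By (15), the component of each $a_j$, $j\in J$, orthogonal to $a$ has norm at most $M\theta$. Thus, for $|z|\le L$,
$$|F(z)-h(\langle a,z\rangle)-\langle g,z\rangle|\le M\theta L.$$
Moreover, $\mathrm{Re}\{\beta U(y+\delta z)\}=\sin(\lambda\delta F(z))/(\lambda\delta)$, which is within $\delta^2L^3$ of $F(z)$. These two bounds give the inequality in A-2.

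Finally, we show that $h$ is rough. We have $|D_rh(0)|=|\Gamma_x(s)|/\delta\ge rM^{-5}/8$, and $D_rh$ is 4-Lipschitz. Hence $|D_rh(t)|\ge rM^{-5}/16$ for $|t|\le rM^{-5}/64$. On this interval $w_1\ge1/2$, and since $h$ is 1-Lipschitz and $w_1$ is smooth,
$$|D_r(hw_1)-w_1D_rh|\le Cr^2.$$
Therefore,
$$\|D_r(hw_1)\|^2\ge r^3M^{-15}/C=M^{-195}/C\ge5M^{-196}.\qquad∎$$

### F. Proof of Theorem 3

Under C-2, enlarge $M$ so that $\Delta=\tau$. Each learner then uses $N\le M^C$ copies. Identify the basis vector of a cell with the normalized indicator function of that cell. We show that the grid states are close to the continuous ones, and then that the measurements can be implemented on them.

By Lemma 4, stated below, translating an $M$-regular density by at most $\zeta$ changes it by at most $CM^2\zeta$ in $L^1$. The same holds for the joint density in (2), because $f$ is 1-Lipschitz and $\sigma\ge1/M$. Averaging over the grid intervals of one coordinate is an $L^1$ contraction, and it changes the density by at most twice this bound. Averaging over cells therefore changes the density by at most $CM^3\zeta$. By L-3 and the Gaussian tail bound, conditioning on the box costs a further $Ce^{-M}$.

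The label $\mathbb 1_K$ can differ from its value at the cell center only within distance $\sqrt n\zeta$ of one of the $m$ hyperplanes. By L-2, this region has probability at most $2M^3\zeta$. Under C-2, the grid label is itself an admissible function $k$, since $\sqrt n\zeta\le\Delta/2$.

Because $\|\sqrt P-\sqrt{P'}\|^2\le\|P-P'\|_{L^1}$, each grid state is within $C(M^3\zeta+e^{-M})^{1/2}$ of its continuous counterpart. For $C_1$ large, substituting all $N$ copies changes the success probability by at most $0.01$.

On a grid state, the position measurement amounts to measuring the cell and choosing a uniform point in it. For the windowed measurement, round each coordinate of $(Y,\Xi)$ to a multiple of $M^{-10}$, as Proposition 3 permits. Merge all values outside $[-R,R]$ into one overflow outcome.

A unit step function satisfies $\|\psi(\cdot+se_j)-\psi\|^2\le4|s|/\zeta$. By the truncation inequality for characteristic functions, $X'\sim|\hat\psi|^2$ then satisfies $\Pr[|X_j'|>R]\le4/(\zeta R)$. By part 3) of Proposition 1, some $R=\mathrm{poly}(1/\zeta)$ makes the probability of any overflow at most $0.01$.

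The measurement of one coordinate now has polynomially many outcomes and acts on a space of polynomial dimension. Its matrix entries are Gaussian integrals in a fixed number of variables, computable to inverse polynomial accuracy in polynomial time. It can therefore be implemented to any inverse polynomial accuracy by polynomially many gates [25, Sections 2.2.8 and 4.5]. Choosing this accuracy so that the total error is at most $0.01$ completes the proof. ∎

**Lemma 4.** If $p$ is $M$-regular and $|u|<1/(9M)$, then $\|p(\cdot+u)-p\|_{L^1}\le54M^2|u|$.

*Proof.* Let $s=9M|u|$ and define $p_s((1-s)x+sx_0)\triangleq e^{-2ns}p(x)$. By (10), both $p$ and $p(\cdot+u)$ dominate $p_s$. Since $\int p_s\ge1-3ns$, their distance is at most $6ns\le54M^2|u|$. ∎

### G. Proof of Corollary 2

By measuring $C/\varepsilon$ labels we can, with probability $0.99$, correctly assert one of the statements $p(K)\le\varepsilon$ and $p(K)\ge\varepsilon/2$. In the first case, output the empty set.

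In the second case, measure the label of each new example and keep the input register when the label is $1$. This produces quantum samples of $\nu=p\mathbb 1_K/p(K)$. With probability $0.99$, $CN/\varepsilon$ examples yield $N$ such samples.

We have $\mathrm E_\nu|X|^2\le2\kappa^2/\varepsilon$. By L-2, every one-dimensional marginal of $\nu$ has density at most $2\kappa/\varepsilon$, and hence variance at least $\varepsilon^2/(48\kappa^2)$. Thus $\nu$ is $(8\kappa/\varepsilon)$-regular, and Theorem 1 applies with $\mu=p$ and with $M$ chosen for this regularity bound. ∎

## References

[1] L. G. Valiant, "A theory of the learnable," *Communications of the ACM*, vol. 27, no. 11, 1984.

[2] A. Frieze, M. Jerrum and R. Kannan, "Learning linear transformations," *Proceedings of FOCS*, 1996.

[3] N. Goyal and L. Rademacher, "Learning convex bodies is hard," *Proceedings of COLT*, 2009.

[4] J. Anderson, N. Goyal and L. Rademacher, "Efficient learning of simplices," *Proceedings of COLT*, 2013.

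[5] A. R. Klivans, R. O'Donnell and R. A. Servedio, "Learning geometric concepts via Gaussian surface area," *Proceedings of FOCS*, 2008.

[6] S. Vempala, "A random-sampling-based algorithm for learning intersections of halfspaces," *Journal of the ACM*, vol. 57, no. 6, 2010.

[7] S. Patel and S. Vempala, "Tight bounds for learning polyhedra with a margin," arXiv:2604.14614, 2026.

[8] S. Li, I. Zadik and M. Zampetakis, "On the hardness of learning one hidden layer neural networks," arXiv:2410.03477, 2024.

[9] S. Kwek and L. Pitt, "PAC learning intersections of halfspaces with membership queries," *Algorithmica*, vol. 22, 1998.

[10] S. Chen, A. R. Klivans and R. Meka, "Efficiently learning one hidden layer ReLU networks from queries," *Proceedings of NeurIPS*, 2021.

[11] N. H. Bshouty and J. C. Jackson, "Learning DNF over the uniform distribution using a quantum example oracle," *SIAM Journal on Computing*, vol. 28, no. 3, 1999.

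[12] S. Arunachalam and R. de Wolf, "Optimal quantum sample complexity of learning algorithms," *Journal of Machine Learning Research*, vol. 19, 2018.

[13] S. Arunachalam, A. B. Grilo and A. Sundaram, "Quantum hardness of learning shallow classical circuits," *SIAM Journal on Computing*, vol. 50, no. 3, 2021.

[14] S. Arunachalam and R. de Wolf, "A survey of quantum learning theory," *ACM SIGACT News*, vol. 48, no. 2, 2017.

[15] L. Lewis, D. Gilboa and J. R. McClean, "Quantum advantage for learning shallow neural networks with natural data distributions," arXiv:2503.20879, 2025.

[16] A. Krivcenko, T. Nguyen and R. de Wolf, "Fast quantum algorithms for learning linear threshold functions," arXiv:2609.40331, 2026.

[17] Y.-K. Liu, "Quantum algorithms using the curvelet transform," *Proceedings of STOC*, 2009.

[18] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

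[19] A. Prékopa, "On logarithmic concave measures and functions," *Acta Scientiarum Mathematicarum*, vol. 34, 1973.

[20] L. Lovász and S. Vempala, "The geometry of logconcave functions and sampling algorithms," *Random Structures and Algorithms*, vol. 30, no. 3, 2007.

[21] M. Fradelizi, "Sections of convex bodies through their centroid," *Archiv der Mathematik*, vol. 69, 1997.

[22] C. Borell, "Convex measures on locally convex spaces," *Arkiv för Matematik*, vol. 12, 1974.

[23] C. Weedbrook et al., "Gaussian quantum information," *Reviews of Modern Physics*, vol. 84, 2012.

[24] S. P. Jordan, "Fast quantum algorithm for numerical gradient estimation," *Physical Review Letters*, vol. 95, 050501, 2005.

[25] M. A. Nielsen and I. L. Chuang, *Quantum Computation and Quantum Information*, Cambridge University Press, 2000.
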